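\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand\OPT{\mathrm{OPT}}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}

\begin{document}

\title{Breaking the Logarithmic Barrier for Total Flow Time\\ on Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of minimizing the total flow time of $n$ jobs on $m$ identical machines, with preemption and migration. Leonardi and Raz gave a logarithmic approximation in 1997, and whether a constant factor is possible has been open since then. We give a polynomial time algorithm with ratio $O(1+(\log^6 n)/m)$, which is constant as soon as $m\ge\log^6 n$. For every $m$ we obtain a constant ratio in quasi-polynomial time. So the nearly logarithmic hardness known for schedules without migration does not carry over to this problem, unless NP has quasi-polynomial time algorithms. Both results rest on one rounding theorem for the configuration LP. It assigns due dates whose cost is within a constant factor of the LP value, and finds a schedule in which only polylogarithmically many jobs are overdue at any time, however many machines there are.
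\end{abstract}

\section{Introduction}
Suppose that $n$ jobs are to be scheduled on $m$ identical machines. Job $j$ is released at time $r_j$ and needs $p_j$ units of processing. At any moment a machine runs at most one job, and a job runs on at most one machine. A job may be interrupted and resumed later, on the same machine or on another one. If job $j$ is completed at time $C_j$, its \emph{flow time} is $C_j-r_j$. The goal is to minimize the total flow time
\[ \sum_{j=1}^n (C_j-r_j). \]
In three-field notation this is $P\,|\,r_j,pmtn\,|\sum F_j$. We write $\OPT$ for the optimum, and $P$ for the ratio of the largest job size to the smallest.

Flow time is a basic measure of quality of service. On one machine it is minimized by the rule Shortest Remaining Processing Time (SRPT) \cite{Sch68}. On two machines the problem is already NP-hard \cite{DLY90}.

\paragraph{The logarithmic barrier:}
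Leonardi and Raz \cite{LR97} proved that SRPT is an $O(\log\min\{n/m,P\})$-approximation, and gave logarithmic lower bounds for all online algorithms. In their list of ten open problems in scheduling, Schuurman and Woeginger \cite{SW99} asked for a constant-factor approximation for this problem and for weighted flow time on one machine. The second question has been answered \cite{BGK18,FKL19,ARW23}. For the first, we know of no guarantee better than that of SRPT when $m$ is part of the input, even in quasi-polynomial time.

More is known when migration is forbidden. Awerbuch, Azar, Leonardi and Regev \cite{AALR02} obtained a logarithmic ratio in that setting, and Bansal \cite{Ban05} gave a quasi-polynomial time approximation scheme for a constant number of machines. For general $m$, Garg and Kumar \cite{GK07} proved super-constant hardness, which was improved to $\Omega(\log^{1-\delta}P)$ for every $\delta>0$ in \cite{GKM08}. On unrelated machines, polylogarithmic bounds come from iterated rounding \cite{BK15} and discrepancy theory \cite{BRS22}. With migration, very general objectives can be approximated well if all jobs are released together \cite{Mos19,BB21}.

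\subsection{Our Results}
Our first result answers the question of Schuurman and Woeginger whenever the number of machines is at least polylogarithmic.

\begin{thm}\label{thm:main}
There is a deterministic polynomial time algorithm for total flow time on $m$ identical machines, with preemption and migration, whose approximation ratio is
\[ O\Big(1+\frac{\log^6 n}{m}\Big). \]
In particular, the ratio is $O(1)$ for $m\ge\log^6 n$.
\end{thm}

The restriction on $m$ can be removed at a price in running time.

\begin{thm}\label{thm:qp}
There is a deterministic $O(1)$-approximation algorithm for the same problem that runs in time $n^{O(\log^6 n)}$ times a polynomial in the input length. Neither the ratio nor the exponent depends on $m$.
\end{thm}

Neither algorithm uses extra speed or extra machines. Together with \cite{GK07,GKM08}, Theorem~\ref{thm:qp} shows that migration changes the offline approximability of total flow time, although the online ratio is logarithmic with or without it. We do not obtain a constant ratio in \emph{polynomial} time for $m=o(\log^6 n)$, and that case remains open.

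The algorithms round a configuration LP, in which each job has a distribution over completion times. The main step is to move the late parts of these distributions onto a few jobs without changing the load at any time. Section~\ref{s:prel} sets up the tools, Section~\ref{s:main} proves the rounding theorem and Theorem~\ref{thm:main}, and Section~\ref{s:ext} proves Theorem~\ref{thm:qp}.

\section{Preliminaries}\label{s:prel}
We assume that $n\ge2$. Logarithms are to base $2$, and $|X|$ is the Lebesgue measure of a set $X$ of times.

\subsection{Slot Schedules}
For an integer $t$, \emph{slot} $t$ is the interval $[t,t+1)$. In a \emph{slot schedule}, at most $m$ distinct jobs receive one unit of processing in each slot. Job $j$ is \emph{alive} in slot $t$ if $r_j\le t<C_j$. If $N(t)$ is the number of alive jobs, the total flow time is $\sum_tN(t)$. The schedule is \emph{non-idling} if it runs $\min\{m,N(t)\}$ jobs in every slot.

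The following is Horn's flow argument \cite{Horn74}, with room for a small deficit. We call $x_j$ the \emph{rate} of job $j$.

\begin{lemma}\label{lem:flow}
Let $r_j,p_j,c_j$ be integers. Suppose that each $x_j:\mathbb{R}\to[0,1]$ vanishes outside $[r_j,c_j)$ and has $\int x_j\le p_j$, and that
\[ \sum_j\int_t^{t+1}x_j\le m\quad\text{for every slot }t,\qquad\quad \sum_j\int x_j>\sum_jp_j-1. \]
Then some non-idling slot schedule has $C_j\le c_j$ for all $j$. It can be found in time polynomial in the number of jobs and slots.
\end{lemma}
\begin{proof}
Join a source to job $j$ with capacity $p_j$, job $j$ to each slot in $[r_j,c_j)$ with capacity $1$, and each slot to a target with capacity $m$. The rates give a flow of value more than $\sum_jp_j-1$. As the capacities are integers, there is an integral flow of value $\sum_jp_j$, and this is a slot schedule. Now scan the slots from left to right. While the current slot has an idle machine and an alive job that is not running, move the last unit of that job to the current slot. No completion time increases.
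\end{proof}

Call an instance \emph{normalized} if it has at most $n$ jobs, with integer release times $r_j\ge0$ and integer sizes $1\le p_j\le n^2$, and asks for a slot schedule that ends by a given integer time $T\le n^4$.

\begin{lemma}\label{lem:norm}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:qp} for normalized instances.
\end{lemma}
\begin{proof}
Scale time so that the largest size is $n^2$. Then $\OPT\ge n^2$. Round all sizes and release times up to integers. Delay an optimal schedule by one unit, and whenever a job is completed, suspend everything else for less than one unit to give that job its extra processing. After rounding the completion times up, each has grown by at most $n+2$. By Lemma~\ref{lem:flow}, the rounded instance has a non-idling slot schedule of cost at most $\OPT+n(n+2)\le3\,\OPT$. Conversely, a schedule for the rounded instance gives one for the original instance whose cost is larger by at most $n\le\OPT$.

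The total size is at most $n^3$, so a non-idling schedule is empty once $n^3$ slots have passed without a release. Hence any longer gap between consecutive release times can be shortened to $n^3$, without changing the non-idling schedules or their costs. If the first release is moved to time $0$, all these schedules end by $T=n^4$. Finally, any slot schedule can be made non-idling by Lemma~\ref{lem:flow}.
\end{proof}

\subsection{The Configuration LP}
For each job $j$ and each integer $C$ with $r_j<C\le T$, the LP has a \emph{copy} of $j$ that is completed by time $C$. The variable $y_{jC}$ is the mass of this copy, and $z_{jCt}$, for $r_j\le t<C$, is the processing that it receives in slot $t$. We minimize $\sum_{j,C}y_{jC}(C-r_j)$ subject to
\begin{align*}
\textstyle\sum_Cy_{jC}&=1 &&\text{for all } j,\\
\textstyle\sum_tz_{jCt}&=p_j\,y_{jC} &&\text{for all } j,C,\\
0\le z_{jCt}&\le y_{jC} &&\text{for all } j,C,t,\\
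\textstyle\sum_{j,C}z_{jCt}&\le m &&\text{for all } t.
\end{align*}
For a normalized instance this is a relaxation of polynomial size. Given a feasible solution, let $F_j=\sum_Cy_{jC}(C-r_j)$, and let $Z=\sum_jF_j$ be its cost. The second and third constraints give $F_j\ge p_j$.

\subsection{Nested Copies}
A standard water-filling argument rearranges copies whose windows end at the same time, so that each of them uses the cheapest part of its window under a common price function.

\begin{lemma}\label{lem:nest}
Let $D$ be an integer. For each $c$ in a finite set, let $w_c>0$, let $s_c<D$ be an integer, and let $u_c(t)\in[0,1]$ for the slots $t$ in $[s_c,D)$, with $u_c(t)=0$ elsewhere. In polynomial time we can find a function $\pi$ and numbers $\alpha_c$ such that the sets
\[ W_c=\{\theta\in[s_c,D):\pi(\theta)<\alpha_c\} \]
are finite unions of half-open intervals and satisfy
\[ |W_c|=\sum_tu_c(t)\quad\text{for all }c,\qquad \sum_cw_c\,|W_c\cap[t,t+1)|=\sum_cw_cu_c(t)\quad\text{for all }t. \]
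\end{lemma}
\begin{proof}
Minimize $\frac12\sum_{c,t}w_cv_c(t)^2$ over variables $v_c(t)\in[0,1]$, $s_c\le t<D$, subject to $\sum_tv_c(t)=\sum_tu_c(t)$ for all $c$ and $\sum_cw_cv_c(t)=\sum_cw_cu_c(t)$ for all $t$. This is a feasible convex quadratic program, so an optimal solution and its Lagrange multipliers can be computed exactly in polynomial time \cite{KTK79}. Write the multipliers as $w_c\alpha_c$ and $-\beta_t$. The optimality conditions say that $v_c(t)$ is the point of $[0,1]$ nearest to $\alpha_c-\beta_t$. Put $\pi(\theta)=\beta_t+\theta-t$ for $\theta\in[t,t+1)$. Then $W_c\cap[t,t+1)=[t,t+v_c(t))$.
\end{proof}

\section{The Main Result}\label{s:main}
Given due dates $d_j\ge r_j$, say that job $j$ is \emph{overdue} in slot $t$ if $d_j\le t<C_j$. We will derive Theorem~\ref{thm:main} from the following rounding theorem.

\begin{thm}\label{thm:round}
Given a normalized instance and a feasible LP solution of cost $Z$, we can find in polynomial time a non-idling slot schedule that ends by time $T$, and due dates $d_j\ge r_j$, such that
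\begin{enumerate}
\item[(i)] $\sum_j(d_j-r_j)=O(Z)$, and
\item[(ii)] in every slot at most $\Delta=O(\log^6n)$ jobs are overdue.
\end{enumerate}
\end{thm}

\subsection{High-level Overview}
By Markov's inequality, all but an $\eps$ fraction of the mass of job $j$ is completed by a time $D_j=r_j+O(F_j/\eps)$. This is the filtering step of Lin and Vitter \cite{LV92}. As in \cite{BP14,BGK18}, we work with deadlines on geometrically growing scales. The processing that the LP gives to $j$ after $D_j$ is its \emph{tail}. To complete $j$ by $D_j$, we must give its tail to another job, a \emph{carrier}, and the carrier must give up the same amount of earlier processing to $j$.

\paragraph{Limitations of volume based arguments:}
The known analyses compare the remaining volume in each size class with that of an optimal schedule. Passing from volume to the number of jobs loses about $m$ jobs per class, as there may be that many nearly finished ones. This is the source of the logarithmic ratio. One would like to collect these small leftovers on a few jobs, but no job can run at rate above $1$. A carrier is therefore useful to $j$ only if it runs at times when $j$ could run faster. Nor can we afford to waste a small fraction of the capacity. Without extra speed, such losses add up over a long busy period.

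\paragraph{New idea:}
After Lemma~\ref{lem:nest}, jobs with a common deadline are linearly ordered, and a higher job runs whenever a lower one does, provided that it has been released. So a job can carry the tails of jobs that are lower and released later. The hard case is that of higher jobs being released later. There an earlier carrier can take over most of a job's need, and what is left lies at times when nearly all the lower jobs are idle. This leftover is useful: a job that has a large one can \emph{give} these times to the lower jobs. One of the two exchanges is nearly always available, and the number of carriers comes out proportional to the LP mass of the tails, plus a polylogarithmic term.

The carriers that account for this additive term may have to stay alive for a very long time, so they could pile up. A final phase relays their tails to later carriers, until enough mass has been collected to pay for one of them.

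\subsection{Algorithm}
Let $\eps=1/32$ and $\Lambda=\lceil4\log n\rceil+7$. The algorithm maintains a rate $x_j$ for each job.

\paragraph{Phase 1: cohorts and tails.}
Let $\ell_j$ be the power of two in $[F_j/\eps,2F_j/\eps)$, and let $D_j$ be the least multiple of $\ell_j$ that is at least $r_j+\ell_j$. Thus
\begin{equation}\label{eq:window}
D_j-2\ell_j<r_j\le D_j-\ell_j.
\end{equation}
A \emph{cohort} is the set of all jobs with given values $k$, $\ell$ and $D$ of $\lfloor\log p_j\rfloor$, $\ell_j$ and $D_j$. Phases 1 and 2 treat each cohort separately.

The \emph{level} of a copy $(j,C)$ with $C>D$ is the least power of two $L\ge\ell$ such that $C\le D+L$. Both $\ell$ and $L$ are less than $2^\Lambda$. By adding up their variables, merge the copies of $j$ with $C\le D$ into one \emph{head}, and for each $L$ merge the copies of level $L$ into one copy of mass $y_j^L$. Ignore copies of mass zero. Markov's inequality gives
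\begin{equation}\label{eq:markov}
\sum_Ly_j^L\le\eps.
\end{equation}
The \emph{tail} $\tau_j^L$ is the rate at which the LP processes the level-$L$ copy of $j$ from time $D$ on. It is constant on each slot, is at most $y_j^L$, and vanishes outside $[D,D+L)$.

Apply Lemma~\ref{lem:nest} to all the merged copies of the cohort. Here $w_c$ is the mass of a copy, $s_c$ is its release time, and $w_cu_c(t)$ is its processing in slot $t<D$. The head of $j$ gets a set
\[ U_j=\{\theta\in[r_j,D):\pi(\theta)<\alpha_j\},\qquad |U_j|=p_j. \]
The sets of the other copies of $j$ are sublevel sets of $\pi$ in the same window, and have measure at most $p_j$. So they are contained in $U_j$. Write them as $U_j\setminus G_j^L$, and call $G_j^L$ a \emph{gap}. The initial rate of $j$ is
\begin{equation}\label{eq:rate}
x_j=\one_{U_j}-\sum_Ly_j^L\,\one_{G_j^L}+\sum_L\tau_j^L,\qquad\text{where}\quad\int\tau_j^L=y_j^L\,|G_j^L|.
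\end{equation}
Order the cohort by $\alpha_j$, breaking ties arbitrarily. The words \emph{higher} and \emph{lower} refer to this order.

Tails will be cut into \emph{pieces}. Each piece has a level and a mass. The tail $\tau_j^L$ is a piece of level $L$ and mass $y_j^L$. A piece $\tau$ of mass $w$ may be split into $\phi\tau$ and $(1-\phi)\tau$, of masses $\phi w$ and $(1-\phi)w$ and of the same level. So a piece $\tau$ of mass $w$ always satisfies
\begin{equation}\label{eq:piece}
0\le\tau\le w\qquad\text{and}\qquad\int\tau\le2^{k+1}w.
\end{equation}
If $f\ge0$ and $\int f=\int\tau$, then \emph{$b$ hands $\tau$ to $a$ in return for $f$} means that $f-\tau$ is added to $x_b$ and subtracted from $x_a$. This preserves $\int x_a$, $\int x_b$ and the function $x_a+x_b$.

\paragraph{Phase 2: choosing carriers.}
Go through the levels $L$ in decreasing order. We drop the superscript $L$, and write $\tau_b$ and $G_b$ for what is left of the tail and the gap of $b$. The number $y_b$ stays fixed. There are two kinds of exchange. Both keep $\int\tau_b=y_b|G_b|$, and neither does anything if $G_b$ is empty.
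\begin{itemize}
\item \emph{$a$ serves $b$ directly.} Let $X=G_b\cap U_a$. Job $b$ hands $(|X|/|G_b|)\,\tau_b$ to $a$ in return for $y_b\one_X$, and $G_b$ becomes $G_b\setminus X$.
\item \emph{$a$ serves $b$ indirectly.} This is allowed if
\begin{equation}\label{eq:indirect}
G_a\subseteq[r_b,D)\setminus U_b\qquad\text{and}\qquad|G_a|\ge|G_b|/2.
\end{equation}
Job $b$ hands all of $\tau_b$ to $a$ in return for $y_b(|G_b|/|G_a|)\one_{G_a}$, and $G_b$ becomes empty.
\end{itemize}
At the start of level $L$, the \emph{active} jobs are those that have $y_b>0$ and are not yet carriers. A job that becomes a carrier is no longer active, and it keeps what is left of its own tails.

While the number $N$ of active jobs is at least $16\Lambda$, run the following \emph{round}. Throughout the round, job $b$ has \emph{weight}
\[ \omega_b=y_b+16\eps\Lambda/N\le2\eps, \]
with $N$ taken at the start of the round. A \emph{bundle} is a set of jobs whose weight lies in $[\eps,3\eps)$. Every set of weight at least $\eps$ contains a bundle.
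\begin{enumerate}
\item\label{st:one} For an active job $a$, let $R(a)$ be the set of active jobs $b$ that are lower than $a$ and have $r_b\ge r_a$. While some $R(a)$ has weight at least $\eps$, choose a bundle in it. Job $a$ becomes a carrier and serves the jobs of this bundle directly, and they become inactive.
\item\label{st:two} Cut the active jobs, from lowest to highest, into consecutive blocks $B_1,\dots,B_q$. All blocks but the last are bundles, and the last has weight less than $3\eps$. For each $i<q$, make a job $e_i$ of earliest release time in $B_i$ a carrier. Then let each $e_i$ serve all the active jobs of $B_{i+1}$ directly.
\item\label{st:three} For each active job $b$ with $|G_b|<1/(2n)$, delete $\tau_b$ from $x_b$ and make $b$ inactive.
\item\label{st:four} Sort the active jobs into classes by $\lfloor\log|G_b|\rfloor$. While the active jobs of some class have weight at least $8\eps$, let $a$ be the highest of them, say $a\in B_i$. Choose a bundle of them outside $B_i\cup B_{i-1}\cup R(a)$. Job $a$ becomes a carrier and serves the jobs of this bundle indirectly, and they become inactive.
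\end{enumerate}
When fewer than $16\Lambda$ jobs are active, they all become carriers and the level ends.

Let $Y_L$ be the sum of $y_j^L$ over the cohort. The carriers chosen at level $L$ are \emph{rich} if $Y_L\ge\Lambda^2$, and \emph{poor} otherwise.

\paragraph{Phase 3: relaying.}
A \emph{family} consists of the cohorts with the same $k$, the same $\ell$ and the same parity of $D/\ell$. Number the poor carriers of each cohort $1,2,\dots$. The poor carriers of a family that got the same number form a \emph{chain}. List a chain as $j_1,j_2,\dots$ in increasing order of $D$. By \eqref{eq:window},
\begin{equation}\label{eq:chain}
D_{j_i}<r_{j_{i+1}}.
\end{equation}
Job $j_i$ is a \emph{relay} for level $L$ if $i\equiv\log L\pmod\Lambda$. If $a$ comes after $b$ in the chain, then $b$ \emph{passes} a piece $\tau$ to $a$ by handing $\tau'=\tau\cdot\one_{[D_a,\infty)}$ to $a$ in return for $(\int\tau'/p_a)\one_{U_a}$. The function $\tau'$ takes over the mass and the level of $\tau$, and still satisfies \eqref{eq:piece}. The remainder $\tau-\tau'$ stays in $x_b$, but no longer counts as a piece.

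In each chain, go through the levels $L$ in decreasing order and do the following.
\begin{enumerate}
\item Let $E_j$ be the multiple of $L$ in $[D_j+L,D_j+2L)$. It is non-decreasing along the chain. The jobs that share a value of $E_j$ form a \emph{run}.
\item In each run, scan the jobs that hold level-$L$ pieces of positive mass and have not been made sinks at an earlier level. Collect them into consecutive \emph{groups}, and \emph{close} a group as soon as its level-$L$ pieces have mass at least $\eps$. Only the last group of a run can remain open. The last job of each group becomes its \emph{sink}.
\item Move the level-$L$ pieces of each group to its sink, working from left to right. A job other than the sink that holds any of these pieces passes them to the first later job that is either the sink or a relay for $L$.
\end{enumerate}

\paragraph{Output.}
Let $c_j$ be the least integer such that $x_j$ vanishes from $c_j$ on, and output the schedule of Lemma~\ref{lem:flow}. A rich carrier chosen at level $L$ gets the due date $d_j=D_j+L$. The sink of a closed group gets $d_j=E_j$, taken at the level of that group. Every other job gets $d_j=D_j$.

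\subsection{Analysis}
We first record what the LP pays for.

\begin{lemma}\label{lem:pay}
We have $\sum_j(D_j-r_j)\le4Z/\eps$ and $\sum_{j,L}L\,y_j^L\le2Z$.
\end{lemma}
\begin{proof}
By \eqref{eq:window}, $D_j-r_j<2\ell_j<4F_j/\eps$. Next let $(j,C)$ be a copy of level $L$. If $L=\ell_j$, then $C-r_j>D_j-r_j\ge L$. Otherwise $C-D_j>L/2$ by the choice of $L$. In both cases $L\le2(C-r_j)$.
\end{proof}

The heart of the analysis is the next lemma, which says that Phase 2 works and chooses few carriers.

\begin{lemma}\label{lem:key}
All steps of Phase 2 can be carried out. In each cohort, at most $64Y_L+48\Lambda^2$ carriers are chosen at level $L$. When the phase ends, the following hold for every job $j$.
\begin{enumerate}
\item[(a)] If $j$ is not a carrier, then it holds no piece. If it became a carrier at level $L$, then its pieces have level at most $L$ and total mass at most $4\eps$.
\item[(b)] The rate $x_j$ vanishes before $r_j$, lies in $[1-7\eps,1]$ on $U_j$, and lies in $[0,2\eps]$ on $[r_j,D_j)\setminus U_j$. From time $D_j$ on, it is the sum of the pieces that $j$ holds.
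\end{enumerate}
\end{lemma}

We postpone its proof and first derive Theorems~\ref{thm:round} and~\ref{thm:main}.

\begin{lemma}\label{lem:feas}
The final rates satisfy the hypotheses of Lemma~\ref{lem:flow}, and they vanish from time $T$ on.
\end{lemma}
\begin{proof}
We first check that $0\le x_j\le1$ and that $x_j$ vanishes before $r_j$. For a job outside the chains this follows from Lemma~\ref{lem:key} and \eqref{eq:piece}. So let $j$ be in a chain.

By Lemma~\ref{lem:key}(a), the pieces of a group have mass less than $5\eps$. Job $j$ is a sink at most once and is a relay for at most one level. At that level the groups occupy disjoint stretches of the chain, so $j$ relays the pieces of at most one group. Hence $j$ receives mass at most $10\eps$ in total, and passes on mass at most $4\eps+5\eps=9\eps$.

All jobs of a chain have size at least $2^k$. So by \eqref{eq:piece}, the function given in return for a piece of mass $w$ is at most $2w$. Before time $D_j$, the rate $x_j$ changes only on $U_j$, where it drops by at most $20\eps$ and stays above $1-27\eps>0$. What $j$ gets in return for passing pieces lies after $D_j$, by \eqref{eq:chain}. So from time $D_j$ on, $x_j$ is a sum of non-negative terms. The parts of pieces that $j$ has held add up to at most $4\eps+10\eps$, and the functions it got in return add up to at most $18\eps$. The total is at most $32\eps=1$.

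Phase 1 preserves the LP load of every slot, and gives $\int x_j=p_j$. Handing over a piece preserves both of these. The only other change is the deletion in Step~\ref{st:three} of a round. It happens at most once for each pair $(j,L)$, and removes volume less than $y_j^L/(2n)$. So the total loss is less than $1$, and no slot has more load than in the LP. In particular, there is no load from time $T$ on.
\end{proof}

\begin{lemma}\label{lem:due}
We have $\sum_j(d_j-r_j)=O(Z)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pay}, it is enough to bound $\sum_j(d_j-D_j)$. If $Y_L\ge\Lambda^2$ in a cohort, then Lemma~\ref{lem:key} allows at most $112Y_L$ rich carriers at level $L$, and each contributes $L$. The sink of a closed group at level $L$ contributes less than $2L$. Its group has level-$L$ pieces of mass at least $\eps$, and no piece belongs to two groups. The total mass of level $L$ never increases. Therefore
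\[ \sum_j(d_j-D_j)\le\Big(112+\frac2\eps\Big)\sum_{j,L}L\,y_j^L=O(Z).\qedhere \]
\end{proof}

\begin{lemma}\label{lem:over}
In every slot, at most $\Delta=672\Lambda^6$ jobs are overdue.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:key}, the rate of a job that is not a poor carrier vanishes from its due date on. So only jobs in chains can be overdue. A cohort has at most $112\Lambda^2$ poor carriers at each of at most $\Lambda$ levels, and there are at most $2\Lambda^2$ families. This gives at most $224\Lambda^5$ chains. We show that each has at most $3\Lambda$ overdue jobs in slot $t$.

Consider a job $j=j_i$, and let $j^+=j_{i+\Lambda}$, or the last job of the chain if this index is too large. Any $\Lambda$ consecutive jobs include a relay for every level, so $j$ passes pieces only to jobs that are no later than $j^+$. The remainders of these pieces, and the functions it gets in return, vanish from time $D_{j^+}$ on. If $j$ is not a sink, it passes on all its pieces. If it is a sink at level $L$, it passes on those of higher level and those that it relays. The pieces of its group vanish from time $E_j$ on, as they come from jobs of the same run. Its own pieces of lower level vanish from time $D_j+L\le E_j$ on.

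Now suppose that $j$ is overdue in slot $t$. Then $t\ge d_j\ge D_j$, and there are two possibilities. The first is that $D_j\le t<D_{j^+}$, which holds for at most $\Lambda$ jobs of the chain. The second is that $j$ is the sink of an open group at some level $L$, and $D_j\le t<E_j$. In this case $E_j$ is a multiple of $L$ in $(t,t+2L)$. There are at most two such values for each $L$, and each of them belongs to at most one open group. This accounts for at most $2\Lambda$ more jobs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Lemmas~\ref{lem:feas}, \ref{lem:due} and~\ref{lem:over} give the schedule and its properties. The algorithm makes polynomially many exchanges. All the sets involved are unions of intervals whose endpoints are integers or come from Lemma~\ref{lem:nest}. Every piece is a restriction of an original tail, scaled by a ratio of the measures of two such sets. So all numbers have polynomial length.
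\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:round} to an optimal LP solution, so that $\sum_jp_j\le Z\le\OPT$. Let $A(t)$ be the number of jobs with $r_j\le t<d_j$. Then $N(t)\le A(t)+\Delta$ and $\sum_tA(t)=O(Z)$. The schedule is non-idling. So in a slot with $N(t)\le m$ every alive job runs, and there are at most $\sum_jp_j/m$ other slots. Hence
\[ \sum_tN(t)\le\sum_jp_j+\sum_tA(t)+\frac\Delta m\sum_jp_j=O\Big(1+\frac{\log^6n}{m}\Big)\,\OPT.\qedhere \]
\end{proof}

It remains to prove the key lemma.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Fix a cohort and a level, and consider one round.

\emph{Step~\ref{st:one} removes whole tails.} If $b\in R(a)$, then $\alpha_b\le\alpha_a$ and $r_b\ge r_a$. So $G_b\subseteq U_b\subseteq U_a$, and direct service leaves $b$ with no tail. From the end of this step until the end of the round,
\begin{equation}\label{eq:star}
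R(a)\text{ has weight less than }\eps\text{ for every active job }a.
\end{equation}

\emph{Step~\ref{st:two} leaves only times at which the lower jobs are idle.} Let $a\in B_i$ with $i\ge2$ be active after this step. At the end of Step~\ref{st:one}, the block $B_{i-1}$ was a set of active jobs lower than $a$, of weight at least $\eps$. By \eqref{eq:star}, one of them is released before $a$. Hence so is $e=e_{i-1}$. After $e$ has served $a$, the gap $G_a$ lies in $[r_a,D)\subseteq[r_e,D)$ and misses $U_e$. It follows that $\pi\ge\alpha_e$ on $G_a$, and so
\begin{equation}\label{eq:idle}
G_a\cap U_b=\emptyset\qquad\text{for all }b\in B_1\cup\dots\cup B_{i-2}.
\end{equation}

\emph{Step~\ref{st:four} can be carried out.} By \eqref{eq:star}, the excluded set $B_i\cup B_{i-1}\cup R(a)$ has weight less than $7\eps$. So the rest of the class contains a bundle. As $a$ is the highest job of the class, a job $b$ of this bundle lies in $B_1\cup\dots\cup B_{i-2}$, and $b\notin R(a)$ gives $r_b<r_a$. With \eqref{eq:idle}, this yields the first condition in \eqref{eq:indirect}. The second holds because $a$ and $b$ are in the same class.

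\emph{The number of carriers.} After Step~\ref{st:three}, all active gaps have measure in $[1/(2n),n^2]$, so there are at most $\Lambda$ classes. The round therefore ends with active weight less than $8\eps\Lambda$. By the definition of the weights, fewer than $N/2$ jobs are then active, and their values $y_b$ sum to less than $8\eps\Lambda$. In particular, there are at most $\Lambda$ rounds.

Let $W$ be the total weight at the start of a round. Each carrier chosen in Step~\ref{st:one} or~\ref{st:four} makes a bundle inactive, and Step~\ref{st:two} chooses one carrier from each of several disjoint bundles. So the round chooses at most $2W/\eps$ carriers. We have $W\le Y_L+16\eps\Lambda$ in the first round and $W\le24\eps\Lambda$ in each later one. Counting also the jobs that are active at the end, the number of carriers is at most
\[ (64Y_L+32\Lambda)+48\Lambda(\Lambda-1)+16\Lambda=64Y_L+48\Lambda^2. \]

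\emph{Parts (a) and (b).} A job that becomes inactive without becoming a carrier has no tail left at that level. A carrier is never active again. So in the whole phase it serves only one set of jobs, at the level $L$ where it was chosen, and this set has weight less than $3\eps$. The carrier thus acquires pieces of level $L$ and of mass less than $3\eps$. Its own tails of higher level are gone, and the others have mass at most $\eps$ by \eqref{eq:markov}. This proves (a).

By \eqref{eq:markov} and \eqref{eq:rate}, the rate $x_j$ starts in $[1-\eps,1]$ on $U_j$, and at $0$ elsewhere before $D$. When $j$ is served directly, this only cancels part of a term $-y_j^L\one_{G_j^L}$ in \eqref{eq:rate}, so $x_j$ stays at most $1$. When $j$ is served indirectly at level $L$, which happens at most once, at most $2y_j^L$ is added to $x_j$ on a subset of $[r_j,D)\setminus U_j$. These additions total at most $2\eps$. When $j$ serves a job $b$ in either way, at most $2y_b$ is subtracted from $x_j$ on a subset of $U_j$. These subtractions total at most $6\eps$. This proves (b).
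\end{proof}

\section{Extension to Any Number of Machines}\label{s:ext}
The additive error $\Delta$ in Theorem~\ref{thm:round} is harmless whenever an optimal schedule has more than $\Delta$ alive jobs. At all other times the state of that schedule has a short description, and we can enumerate it.

\bigskip
\noindent{\bf Theorem~\ref{thm:qp} (restated):} {\em For every $m$, a deterministic algorithm finds an $O(1)$-approximation in time $n^{O(\log^6n)}$ times a polynomial in the input length.}

\begin{proof}
By Lemma~\ref{lem:norm}, we may assume that the instance is normalized. A \emph{state} at an integer time $t\in[0,T]$ is a set $\sigma$ of at most $\Delta$ jobs released before $t$, together with an integer remaining size in $[1,p_j]$ for each $j\in\sigma$. It stands for the situation in which all other jobs released before $t$ are complete. There are $n^{O(\Delta)}$ pairs $(t,\sigma)$, and they will be the nodes of a directed graph.

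Consider two nodes $(t,\sigma)$ and $(t',\sigma')$ with $t<t'$. Let $J$ consist of $\sigma$ and the jobs released in $[t,t')$. For $j\in J$, let $q_j$ be its remaining size in $\sigma$, or $p_j$ if $j\notin\sigma$. Let $q_j'$ be its remaining size in $\sigma'$, or $0$ if $j\notin\sigma'$. Suppose that $\sigma'\subseteq J$ and that $q_j'\le q_j$ for all $j\in J$. Form the instance in which job $j\in J$ has release time $\max\{r_j,t\}$ and size $q_j-q_j'$, jobs of size zero are left out, and the schedule must end by $t'$. This instance is normalized. If its LP is feasible, round an optimal solution by Theorem~\ref{thm:round}. We get a schedule for $[t,t')$ that leads from $\sigma$ to $\sigma'$. Add an arc between the two nodes whose length is
\[ \sum_{s=t}^{t'-1}N(s), \]
where $N(s)$ counts the alive jobs of the original instance. In particular, a job of $\sigma'$ is counted until time $t'$.

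A path from $(0,\emptyset)$ to $(T,\emptyset)$ gives a schedule whose total flow time is the length of the path. The algorithm returns the schedule of a shortest such path. Its running time is as claimed.

Fix an optimal slot schedule, and let $N^*(s)$ be its number of alive jobs in slot $s$. Call an integer time $t$ \emph{light} if, in this schedule, at most $\Delta$ jobs released before $t$ are unfinished at time $t$. Each light time defines a node, and the times $0$ and $T$ define $(0,\emptyset)$ and $(T,\emptyset)$. Let $t<t'$ be consecutive light times, and put $K=\sum_{s=t}^{t'-1}N^*(s)$. The optimal schedule shows that the LP for the two nodes is feasible and has value at most $K$. So the arc between them exists. It suffices to show that its length is $O(K)$.

If $t'=t+1$, the length is $|J|=K$. Otherwise every slot $s$ in $[t,t')$ has an endpoint that is not light. The more than $\Delta$ jobs that are released before this endpoint and unfinished at it are all alive in slot $s$. Hence $\Delta(t'-t)\le K$. The jobs of $\sigma'$ are alive in the same slots of $[t,t')$ in both schedules, so they contribute at most $K$ to the length. By Theorem~\ref{thm:round}, the other jobs contribute at most $O(K)+\Delta(t'-t)=O(K)$.
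\end{proof}

We made no attempt to optimize the constants or the exponent $6$. The same proof, with states of at most $h$ jobs, gives ratio $O(1+(\log^6n)/h)$ in time $n^{O(h)}$. A constant ratio in polynomial time for small $m$ would seem to need a relaxation that replaces this enumeration. It would also be interesting to know whether the constant in Theorem~\ref{thm:round}(i) can be brought down to $1+\delta$ while $\Delta$ stays polylogarithmic. With a finer normalization, this would give a quasi-polynomial time approximation scheme.

\end{document}
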